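# Weak localization for the two-dimensional Anderson model with small potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the weak localization law for the Anderson Hamiltonian on $\mathbb Z^2$ with a Gaussian potential of small strength $\lambda$. Inside the band, and on all polynomial time scales beyond $\lambda^{-4}$, the Kubo conductivity decreases like $(4\pi^2)^{-1}$ times the logarithm of the time scale. The coefficient depends neither on the energy nor on $\lambda$. As a consequence we obtain the leading term of the beta function in the scaling theory of localization. The proof uses a stochastic flow for the resolvent, along which time reversal symmetry turns the main drift of the conductivity into a square.

## 1 Introduction

The Anderson Hamiltonian is the random operator
$$H=H_0+\lambda V,\qquad (H_0f)(x)=-\sum_{|y-x|=1}f(y),\qquad x\in\mathbb Z^2,$$
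where $V$ is an i.i.d. potential. A basic question is which universal effects a small potential has on large scales. At the bottom of the spectrum, Chouk, Gairing and Perkowski [CGP] answered it on boxes of side $\lambda^{-1}$: after a logarithmically divergent shift, the rescaled eigenvalues converge to those of the white noise operator of [AC].

Inside the band a wave travels a distance $\lambda^{-2}$ between collisions, and on larger scales it diffuses. Its transport at energy $E$ and time scale $\eta^{-1}$ is measured by the Kubo conductivity (see [AG])
$$\sigma_\lambda(\eta)=\frac{\eta^2}{\pi}\sum_{x\in\mathbb Z^2}x_1^2\,\mathbb E\big|(H-E-i\eta)^{-1}_{0x}\big|^2 .$$
Kinetic theory gives a value of order $\lambda^{-2}$ which does not depend on $\eta$ once $\eta$ is small.

Kinetic theory ignores that a closed path interferes constructively with its time reversal. A formal computation weighs this effect by the return probability of a planar diffusion, between the mean free path and the diffusion length $\ell=\lambda^{-1}\eta^{-1/2}$. It predicts the correction
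$$-\frac1\pi\int_{\ell^{-1}<|p|<\lambda^2}\frac{dp}{(2\pi)^2|p|^2}=-\frac1{4\pi^2}\log\frac{\lambda^2}{\eta}.\tag{1.1}$$
This is *weak localization*, predicted in 1979 by Abrahams, Anderson, Licciardello and Ramakrishnan [AALR] and by Gor'kov, Larkin and Khmel'nitskii [GLK]. It is the basis of their picture that two-dimensional systems have no metallic phase, and of the expected localization length $\exp(c\lambda^{-2})$; see [LR].

Here we prove this law for Gaussian potentials. Theorem 2.2 states that for any $\kappa\in(0,1]$ and any large $b$,
$$\sigma_\lambda(\eta')-\sigma_\lambda(\eta)=\frac1{4\pi^2}\log\frac{\eta'}{\eta}+o(1),\qquad \lambda^b\le\eta\le\eta'\le\lambda^{4+\kappa}.$$
Each term on the left is of order $\lambda^{-2}$. The exponent $4$ is the natural one, because for larger $\eta$ the kinetic approximation itself varies by $\lambda^{-4}\eta$. Corollary 2.3 gives the beta function. We do not treat non-Gaussian potentials, and we do not reach the exponentially small $\eta$ at which (1.1) would cancel the kinetic term.

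Earlier rigorous work concerns the leading order. Erdős, Salmhofer and Yau [ESY] derived diffusion slightly beyond the kinetic time for $d\ge3$. Black, Drogin and Hernández [BDH] treated $d=2$ for $\eta\gg\lambda^{2+2/13}$, and they point out that their approach cannot pass the time scale $\lambda^{-4}$. Much longer scales have been reached for random band matrices [YY, DYYY, LY]. Two recent preprints announce, for uniform potentials, absolutely continuous spectrum for $d\ge3$ [O1] and pure point spectrum for $d=2$ [O2]. We know of no earlier proof of (1.1).

We use several ideas from this literature. Following the resolvent along a stochastic characteristic is the method of [SW, YY], and induction over products of resolvents is familiar from [CES]. Fourth powers of resolvent entries were used for the Anderson model in [BDH]. The three a priori controls of Section 3.2 (the entrywise square, the row fourth moments, and the graph Laplacian given by the Ward identity) are those of [O1]. We prove the two-dimensional version that we need. Our main contribution is to compute the drift of the conductivity to a relative precision better than $\lambda^2$.

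Section 2 introduces the flow and states the results. Section 3 contains the a priori bounds and shows that the resolvent is local on the scale $\ell$. Section 4 estimates products of resolvents and currents, and Section 5 computes the drift.

## 2 Mathematical set up

We make two assumptions.

**(H$_{\rm pot}$)** The $V_x$ are independent standard Gaussian variables.

**(H$_{\rm en}$)** The energy $E$ is fixed and $0<|E|<4$.

The symbol of $H_0$ is $e(k)=-2\cos k_1-2\cos k_2$. Set
$$\rho(E)=\int_{\mathbb T^2}\delta(e(k)-E)\frac{dk}{4\pi^2},\qquad \nu(E)=\int_{\mathbb T^2}4\sin^2k_1\,\delta(e(k)-E)\frac{dk}{4\pi^2}.$$

Fix $b>5$. Constants may depend on $E$ and $b$. An event holds *with high probability* if it fails with probability $O(\lambda^n)$ for every $n$. We write $X\prec X'$ if, for every $\delta>0$, $|X|\le\lambda^{-\delta}X'$ with high probability, uniformly in all parameters. A quantity is *negligible* if it is $\prec\lambda^n$ for every $n$. Negligible errors are omitted from formulas.

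The resolvent expressions below and their derivatives in the potential are bounded by deterministic powers of $\lambda^{-1}$. So bounds in the sense of $\prec$ pass to moments. By a union bound over a fine grid, they also hold for all times simultaneously.

The Combes–Thomas bound $|(H-z)^{-1}_{xy}|\le2(\operatorname{Im}z)^{-1}e^{-c\operatorname{Im}z|x-y|}$ holds for every real potential and $0<\operatorname{Im}z\le1$; see [AW, Chapter 10]. We may therefore replace $\mathbb Z^2$ by a torus of odd side $L\simeq\lambda^{-3b}$ with $N=L^2$ sites. We write $\langle A\rangle=N^{-1}\operatorname{tr}A$, and $\int dp$ denotes the normalized sum over the dual torus.

Vectors are identified with diagonal matrices. We write $\bar A$ for the entrywise conjugate, $A\circ A'$ for the entrywise product, and $\|A\|$ for the operator norm. The largest $\ell^q$ norm of a row or column of $A$ is $\|A\|_{(q)}$.

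Let $(\partial A)_{xy}=(x-y)_1A_{xy}$, using the shortest representative of $x-y$. On products of resolvents, $\partial$ obeys the Leibniz rule up to negligible errors. The current $J=\partial H_0$ is real and antisymmetric.

Let $B=(B_x)$ be independent Brownian motions and $G=(H_0+B(t)-z)^{-1}$. Then $G^T=G$, $\partial G=-GJG$ and $G\bar G=\operatorname{Im}G/\operatorname{Im}z$. Using also $\langle GJGJ\rangle=\langle G\,\partial J\rangle$, we obtain
$$S(t,z):=(\operatorname{Im}z)^2\,\mathbb E\langle(\partial G)^*\partial G\rangle=\tfrac12\operatorname{Re}\mathbb E\langle G\,\partial J\rangle-\tfrac12\mathbb E\langle GJ\bar GJ\rangle .\tag{2.1}$$
In particular $\pi\sigma_\lambda(\eta)=S(\lambda^2,E+i\eta)$.

**Lemma 2.1.** *Let $T\in[\lambda^2/2,\lambda^2]$, $|z-E|\le\lambda^3$ and $\operatorname{Im}z\ge\lambda^b$. There is $w$ such that $M=(H_0-w)^{-1}$ and $m=M_{00}$ satisfy $w-Tm=z$ and $m=m_E+O(\lambda^2)$. Here $m_E$ depends only on $E$, and $\operatorname{Im}m_E=\pi\rho(E)$. With $z_t=w-tm$, the resolvent $G_t=(H_0+B(t)-z_t)^{-1}$ solves*
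$$dG=-G\,dB\,G+GgG\,dt,\qquad g_x=G_{xx}-m,\qquad G_0=M.\tag{2.2}$$

*Proof.* The density $\rho$ is analytic near $E$, so its Stieltjes transform is $m_E+O(|w-E|)$. Hence $w\mapsto z+Tm(w)$ maps the disc $|w-E-Tm_E|\le2\lambda^3$ into itself, and it has a fixed point. Equation (2.2) is Itô's formula. ∎

Along such a characteristic we write
$$\mu=\operatorname{Im}m\simeq1,\qquad\eta=\eta_t=\operatorname{Im}z_t=\eta_0-\mu t,\qquad \ell=\ell_t=\lambda^{-1}\eta_t^{-1/2},\qquad D=\frac{S(0,w)}{2\mu}.$$
Note that $\eta_0\simeq\lambda^2$, $\lambda^2\ell^2=\eta^{-1}$ and $\int_0^Tdt/\eta_t\prec1$.

**Theorem 2.2.** *Assume (H$_{\rm pot}$) and (H$_{\rm en}$), and let $\kappa\in(0,1]$ and $b>5$. As $\lambda\to0$, uniformly in $\lambda^b\le\eta\le\eta'\le\lambda^{4+\kappa}$,*
$$\sigma_\lambda(\eta')-\sigma_\lambda(\eta)=\frac1{4\pi^2}\log\frac{\eta'}{\eta}+O(\lambda^{\kappa/20}),\qquad\sigma_\lambda(\eta)=\frac{\nu(E)}{2\pi\rho(E)\lambda^2}\big(1+O(\lambda^{1/3})\big).$$

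*Proof.* By (3.8) below, $S(T,z)=S(0,w)(1+O_\prec(\lambda^{1/2}))$. Parseval's identity gives
$$S(0,w)=\int4\sin^2k_1\,\big(\operatorname{Im}\hat M(k)\big)^2dk=\frac{\pi\nu(E)}{2\eta_0}(1+O(\lambda)).$$
For $T=\lambda^2$ and $z=E+i\eta$ we have $\eta_0=\pi\rho(E)\lambda^2(1+O(\lambda^2))$. This proves the second formula.

For the first, follow the characteristics ending at $z=E+i\eta$ and $z'=E+i\eta'$ backwards for a time $\tau=\lambda^{3+\kappa/2}$. They arrive at points $u,u'$ with imaginary parts of order $\tau$, and $|u-u'|\lesssim\lambda^{4+\kappa}$. Proposition 5.3 gives
$$S(T,z)-S(T-\tau,u)=-\frac1{4\pi}\log\frac{\operatorname{Im}u}{\eta}+O_\prec(\lambda^{\kappa/16}),$$
and likewise for $z'$.

Every point of the segment $[u,u']$ is the endpoint of a characteristic with terminal time $T-\tau$. So by (2.1) and Proposition 4.1, on this segment
$$|\nabla_zS|\lesssim|\mathbb E(GJ\bar GJG)_{00}|+|\mathbb E\langle G^2\partial J\rangle|\prec\lambda^{-1}\tau^{-1}.$$
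Thus $S(T-\tau,u)-S(T-\tau,u')\prec\lambda^{\kappa/2}$. Subtracting the two identities and dividing by $\pi$ completes the proof. ∎

**Corollary 2.3.** *There is $c>0$ such that, in the same range, $\eta\,\sigma_\lambda'(\eta)=(4\pi^2)^{-1}+O(\lambda^c)$. Equivalently, the conductance $\mathsf g=2\pi\sigma_\lambda$ and the length $\ell=\lambda^{-1}\eta^{-1/2}$ satisfy*
$$\frac{d\log\mathsf g}{d\log\ell}=-\frac{1+O(\lambda^c)}{\pi\mathsf g}.$$

*Proof.* In the Hilbert–Schmidt norm per unit volume, $\partial(G^j)$ is at most $j\eta^{1-j}$ times $\partial G$. Hence $|(\eta\partial_\eta)^j\sigma_\lambda|\lesssim_j\sigma_\lambda\lesssim\lambda^{-2}$. Interpolate between this bound for large $j$ and Theorem 2.2, using the Landau–Kolmogorov inequality on unit intervals in $\log\eta$. ∎

## 3 Analysis of the resolvent flow

Set $K=G\circ\bar G$ and $\tilde K=G\circ G$. The Ward identity says that $r_x:=\sum_yK_{xy}=\operatorname{Im}G_{xx}/\eta$. The graph Laplacian $\mathcal E=r-K$ has the quadratic form
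$$\mathcal E(a)=\tfrac12\sum_{x,y}K_{xy}|a_x-a_y|^2=\tfrac12\|[a,G]\|_{HS}^2 .$$
We compare these matrices with the convolution operators
$$\Theta_t=K_0(1-tK_0)^{-1},\qquad\tilde\Theta_t=\tilde K_0(1-t\tilde K_0)^{-1},\qquad Q_t=\mu/\eta_t-\Theta_t .$$
They solve $\dot\Theta=\Theta^2$, $\dot{\tilde\Theta}=\tilde\Theta^2$ and $\dot Q=2\mu Q/\eta-Q^2$. The kernel of $\Theta_t$ is nonnegative, with row sums $\mu/\eta_t$. The propagator $U_{s,t}=1+(t-s)\Theta_t$ satisfies $U_{s,t}\Theta_s=\Theta_t$, and its norm on every $\ell^q$ is at most $\eta_s/\eta_t$.

### 3.1 Estimation of the deterministic operators

**Lemma 3.1.** *We have $\|M\|_{(4)}\prec1$, $\|\tilde\Theta_t\|\lesssim\eta_0^{-1}$ and $D\simeq\lambda^{-2}$. The symbols satisfy*
$$\hat Q(p)\simeq\eta^{-1}\min(1,\ell^2|p|^2),\qquad\int_{|p|\ge A/\ell}\hat\Theta(p)^2dp\prec1+\frac{\lambda^2}{\eta(1+A^2)}\quad(A\ge0),\tag{3.1}$$
$$\hat\Theta(p)=\frac{\mu}{\eta+D|p|^2(1+O(\lambda^{-4}|p|^2))}\qquad(|p|\le c\lambda^2).\tag{3.2}$$

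*Proof.* For $u$ near $E$ the curve $\{e=u\}$ has nonvanishing curvature. Stationary phase on these curves, followed by integration against $|u-w|^{-1}du$, gives $|M_{0x}|\prec(1+|x|)^{-1/2}$. With the Combes–Thomas bound this yields $\|M\|_{(4)}\prec1$.

Parseval's identity gives
$$2\mu/\eta_0-2\operatorname{Re}\hat{\tilde\Theta}_0(p)=\int\big|\hat M(k)-\overline{\hat M(k+p)}\big|^2dk\ge\int(\operatorname{Im}\hat M)^2dk\gtrsim\eta_0^{-1}.$$
Since $t<\eta_0/\mu$, it follows that $|1-t\hat{\tilde\Theta}_0|\gtrsim1$. This bounds $\tilde\Theta_t$.

Now write $\hat\Theta_0=\beta\mu/\eta_0$. Then
$$1-\beta(p)=\frac{\eta_0}\mu\sum_x|M_{0x}|^2(1-\cos p\cdot x)=\frac{\eta_0}{2\mu}\int|\hat M(k)-\hat M(k+p)|^2dk .$$
By Parseval, $\sum_x|x|^{2j}|M_{0x}|^2\simeq\eta_0^{-2j-1}$ for $j=1,2$. So $D\simeq\lambda^{-2}$ and, by lattice symmetry, $\eta_0(1-\beta)=D|p|^2(1+O(\lambda^{-4}|p|^2))$.

For a lower bound, take $k$ near a point $(k_*,k_*)$ with $-4\cos k_*=E$. Averaged over the sign changes of $k_1$ and $k_2$, the square of $e(k+p)-e(k)$ equals
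$$4\Big(\sum_j\cos k_j(1-\cos p_j)\Big)^2+4\sum_j\sin^2k_j\sin^2p_j\gtrsim|p|^2 .$$
Thus $|e(k+p)-e(k)|\gtrsim|p|$ on a part of the shell $|e(k)-\operatorname{Re}w|\le\eta_0$ of measure $\gtrsim\eta_0$. There $|\hat M(k)-\hat M(k+p)|\gtrsim\eta_0^{-1}\min(1,|p|/\eta_0)$. Hence $1-\beta\simeq\min(1,|p|^2/\eta_0^2)$.

The claims now follow from
$$\hat\Theta=\frac{\mu\beta}{\beta\eta+(1-\beta)\eta_0},\qquad\hat Q^{-1}=\frac\eta\mu\Big(1+\frac{\beta\eta}{(1-\beta)\eta_0}\Big).$$
In particular, the first formula gives $|\hat\Theta|\lesssim|\hat\Theta_0|+\eta^{-1}(1+\ell^2|p|^2)^{-1}$, and $\int\hat\Theta_0^2=\|M\|_{(4)}^4$. ∎

### 3.2 A priori bounds

Interpolation and the Schur test give, for any matrices,
$$\|A\|_{2\to4}^2\le\|A\|\|A\|_{(2)},\qquad\|A\circ A'\|_{q\to q}\le\|A\|_{(2)}\|A'\|_{(2)}.\tag{3.3}$$
Applying Cauchy–Schwarz and the first bound in each row, we also get
$$\sum_{x,z}|A_{xz}|^2|(RA')_{xz}|^2\le\|A\|_{(4)}^2\|A'\|\|A'\|_{(2)}\|R\|_{HS}^2 .\tag{3.4}$$
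On vectors of mean zero, define $\Xi=Q^{-1/2}\mathcal EQ^{-1/2}-1$.

**Proposition 3.2.** *For $t\le T$,*
$$\|g\|_\infty\prec\lambda,\qquad\|G\|_{(4)}^4\prec\lambda^2/\eta,\qquad\|\tilde K-\tilde\Theta\|\prec\lambda^{1/2}/\eta,\qquad\|\Xi\|\prec\lambda^{1/2}.$$

*Proof.* Fix a small $\delta>0$, and set $\phi=\lambda^{2-2\delta}$ and $\psi=\lambda^{1/2-\delta}$. Stop the flow when one of the bounds
$$\|g\|_\infty\le\psi^2,\qquad\|G\|_{(4)}^4\le\phi/\eta,\qquad\|\tilde K-\tilde\Theta\|\le\psi/\eta,\qquad\|\Xi\|\le\psi$$
fails. They all hold strictly at $t=0$. We improve each by a power of $\lambda$ up to the stopping time, using Lemma A.1 for the martingales. Before stopping we have $r=(\mu+O(\psi^2))/\eta$, $\|G\|_{2\to4}\lesssim\eta^{-3/4}$ and $\|K-\Theta\|\lesssim\psi/\eta$.

*Step 1.* By (2.2),
$$d\tilde K=\big(\tilde K^2+2G\circ(GgG)\big)dt+\sum_zA_z\,dB_z,\qquad(A_zv)_x=-2G_{xz}(GvG)_{xz}.$$
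The $A_z$ are symmetric, and (3.4) gives $\sum_z\|A_zv\|^2\lesssim\phi^{1/2}\eta^{-3}\|v\|^2$. So the martingale is $\prec\phi^{1/4}/\eta$. Moreover, $\|G\circ(GgG)\|\lesssim\psi^2\eta^{-2}$ and
$$\|\tilde K^2-\tilde\Theta^2\|\lesssim\eta_0^{-1}\|\tilde K-\tilde\Theta\|+\psi^2\eta^{-2}.$$
Since $T\lesssim\eta_0$, Gronwall's lemma yields $\eta\|\tilde K-\tilde\Theta\|\prec\phi^{1/4}+\psi^2\ll\psi$.

*Step 2.* We have $dg=-\tilde K\,dB+\tilde Kg\,dt$, and each coordinate of the martingale is $\prec\phi^{1/2}$. Interpolation between $\ell^2$ and $\ell^\infty$ gives $\|\tilde K\|_{q\to q}\lesssim\eta^{-1}(\eta/\eta_0+\psi)^{2/q}$. Hence
$$\int\|\tilde K\|_{q\to q}\,dt\le C_q\qquad(2\le q<\infty).\tag{3.5}$$
Gronwall's lemma in $\ell^q$ gives $\|g\|_\infty\prec N^{1/q}\phi^{1/2}$. As $q$ is arbitrary, $\|g\|_\infty\prec\phi^{1/2}\ll\psi^2$.

*Step 3.* Fix $x$. Put $f=\|Ge_x\|_4^4$, $k=Ke_x$, $\tilde k=\tilde Ke_x$ and $u_z=K_{xz}\bar G_{xz}$. Then
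$$df=\big(4\langle k,Kk\rangle+2\operatorname{Re}\langle\tilde k,\tilde K\tilde k\rangle+4\operatorname{Re}u^TGgGe_x\big)dt-4\sum_z\operatorname{Re}\big(G_{xz}(Gu)_z\big)dB_z .$$
By (3.1),
$$\langle k,Kk\rangle\le\|k\|_2\|k\|_1\|\Theta e_0\|_2+C\psi\phi\eta^{-2}\prec(\lambda\phi^{1/2}+\psi\phi)\eta^{-2}.$$
The second drift term is $\lesssim f/\eta_0+\psi\phi\eta^{-2}$. Since $\|u\|_{4/3}=f^{3/4}$, the third is $\lesssim\phi^{3/4}\psi^2\eta^{-2}$.

We also have $\|Gu\|_\infty\le\phi/\eta$ and, by duality, $\|Gu\|_2\lesssim\phi^{3/4}\eta^{-3/2}$. So the quadratic variation grows at rate $\lesssim f^{1/2}\|Gu\|_4^2\lesssim\phi^{9/4}\eta^{-3}$. Altogether
$$\eta f\prec\lambda\phi^{1/2}+\psi\phi+\psi^2\phi^{3/4}+\phi^{9/8}\ll\phi .$$

*Step 4.* The drift of $K$ is $K^2+2\operatorname{Re}\bar G\circ(GgG)$. For real $a$, the first term contributes to the drift of $\mathcal E(a)$ the amount
$$\tfrac12\sum_{x,y,z}(a_x-a_y)^2K_{xz}K_{zy}=\sum_{x,z}r_zK_{xz}(a_x-a_z)^2-\|\mathcal Ea\|^2 .$$
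Because $a$ commutes with $g$, we have $[a,GgG]=[a,G]gG+Gg[a,G]$. So the second term contributes $O(\psi^2/\eta)\mathcal E(a)$. The drift of $\mathcal E$ is therefore $2\mu\mathcal E/\eta-\mathcal E^2+O(\psi^2/\eta)Q$ in the sense of forms. It follows that
$$d\Xi=\big(-\tfrac12(Q\Xi+\Xi Q)-\Xi Q\Xi+O(\psi^2/\eta)\big)dt+d\mathcal M,\qquad d\mathcal M=\sum_zQ^{-1/2}A_zQ^{-1/2}dB_z,\tag{3.6}$$
where now $(A_za)_x=-2\operatorname{Re}\big(G_{xz}([a,\bar G]G)_{xz}\big)$.

By (3.4) and Cauchy–Schwarz,
$$\sum_z\|A_za\|_2^2\lesssim\phi^{1/2}\eta^{-2}\mathcal E(a),\qquad\sum_z\|A_za\|_1^2\lesssim\eta^{-3}\mathcal E(a).$$
For $h$ of mean zero, (3.1) gives $\langle h,Q^{-1}h\rangle\lesssim\eta\|h\|_2^2+\eta\ell^{-2}\log L\,\|h\|_1^2$. Thus
$$\sum_z\|Q^{-1/2}A_za\|^2\lesssim(\phi^{1/2}+\lambda^2\log L)\,\eta^{-1}Q(a),$$
and $\|\mathcal M\|\prec\phi^{1/4}$.

Since $Q\ge0$, the linear part of (3.6) generates a contraction. Duhamel's formula for $\Xi-\mathcal M$, together with $\|Q\|\lesssim1/\eta$, gives $\|\Xi\|\prec\phi^{1/4}+\psi^2\ll\psi$.

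With high probability the flow is therefore never stopped, and $\delta$ was arbitrary. ∎

In particular,
$$\|G\|_{(2)}^2\le(\mu+O_\prec(\lambda))/\eta,\qquad\|K-\Theta\|\prec\lambda^{1/2}/\eta .\tag{3.7}$$
Testing the bound on $\Xi$ with $e^{2\pi ix_1/L}$, and using (3.2) and the Combes–Thomas bound, we get
$$S(t,z_t)=2\mu D\,(1+O_\prec(\lambda^{1/2})).\tag{3.8}$$

### 3.3 Locality on the diffusive scale

Fix a smooth function $0\le\chi\le1$ which is supported in the unit disc and equals one on the disc of radius $1/2$. For $R\le L/2$, multiplying the entries of $A$ by $(x-y)_1^j\chi((x-y)/R)$ gives a matrix of norm at most $C_jR^j\|A\|$. To see this, expand the multiplier in plane waves, each of which acts by a unitary conjugation.

**Proposition 3.3.** *For every $\delta>0$, the entries $G_{xy}$ and $\Theta_{xy}$ are negligible for $|x-y|\ge\lambda^{-\delta}\ell$. Consequently $\|\partial^jG\|\prec\ell^j/\eta$.*

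*Proof.* The kernel $\eta\Theta/\mu$ is the law of a symmetric random walk after a geometric number of steps. This number has mean $\eta_0/\eta$, and the steps have size $\prec\lambda^{-2}$. Hoeffding's inequality gives the claim for $\Theta$.

For $G$, let $R=R_t=\lambda^{-\delta}\ell_t$ with $\delta$ small. We first show that
$$\sum_{|x-z|>R}K_{zx}\prec\lambda^{2\delta}/\eta .\tag{3.9}$$
Fix $t$ and $z$, and set $a=\chi((\cdot-z)/R_t)$ and $a_s=U_{s,t}a$. Then $\|a_s\|_\infty\le\eta_s/\eta_t$ and $\|\nabla a_s\|_2\lesssim\eta_s/\eta_t$. The drift of $(K_sa_s)_z$ is
$$\big(K(K-\Theta)a_s\big)_z+2\operatorname{Re}(GgGa_s\bar G)_{zz}.$$
Write $K-\Theta=(r-\mu/\eta)-(\mathcal E-Q)$. By Proposition 3.2 and (3.1), we have $\|(\mathcal E-Q)a_s\|_2\prec\lambda^{1/2}\ell_s/\eta_t$ and $\|Ke_z\|_2\prec\lambda\eta_s^{-1/2}$. The remaining terms are $\prec\lambda/(\eta_s\eta_t)$. So the drift is $\prec\lambda^{1/2}/(\eta_s\eta_t)$. By (3.3), the quadratic variation grows at rate $\prec\lambda/(\eta_s\eta_t^2)$.

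It follows that $(K_ta)_z=(\Theta_ta)_z+O_\prec(\lambda^{1/2}/\eta_t)$. Finally, $(\Theta_ta)_z=\mu/\eta_t+O(\ell_t^2R_t^{-2}/\eta_t)$ by (3.1). This proves (3.9).

Next let $n\ge10$ and $M_n=\mathbb E\sum_x|x|^nK_{0x}$. By stationarity,
$$\dot M_n=\mathbb E\sum_{x,y}|x-y|^nK_{0x}K_{0y}+2\operatorname{Re}\mathbb E\,N^{-1}\sum_{x,y}|x-y|^n\bar G_{xy}(GgG)_{xy}.$$
In the first sum we may assume $|y|\le|x|$, at the cost of a factor $2$. Bound $|x-y|^n$ by $2|x|^n+C_nR^n$ if $|y|\le R$, and by $2^n|x|^n$ otherwise. By (3.7) and (3.9), this sum contributes at most $(4\mu+o(1))M_n/\eta+C_nR^n\eta^{-2}$.

For the second sum, let $\tau_v(A)$ be the Hilbert–Schmidt norm of the entries of $A$ with $|x-y|>v$. Let $A^v$ be the truncation of $A$ by $\chi((x-y)/v)$. Then
$$GgG=(G-G^v)gG+G^vg(G-G^v)+G^vgG^v,$$
and the last term has range $2v$. So $\tau_{2v}(GgG)\lesssim\|g\|_\infty\eta^{-1}\tau_{v/2}(G)$. Square this and integrate against $v^{n-1}dv$. By Cauchy–Schwarz, the second sum contributes $o(1)M_n/\eta$.

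Thus $\dot M_n\le5\mu M_n/\eta+C_nR^n\eta^{-2}$. Also $M_n(0)\prec\ell_0^n/\eta_0$. Since $R_t\propto\eta_t^{-1/2}$ and $n\ge10$, we obtain $M_n\prec R^n/\eta$. Markov's inequality with large $n$ proves the claim with $2\delta$ in place of $\delta$. The bound on $\partial^jG$ follows from the multiplier estimate. ∎

Call a stationary field $\xi$, depending smoothly on $B(t)$, *local* if $\xi$ and its gradient are bounded by a power of $\lambda^{-1}$ and if, for every $\delta>0$, the derivative $\partial\xi_0/\partial B_z$ is negligible for $|z|\ge\lambda^{-\delta}\ell$.

**Lemma 3.4.** *Let $\xi,\xi'$ be centered local fields. Then $\mathbb E\,\xi_x\bar\xi'_0$ is negligible for $|x|\ge\lambda^{-\delta}\ell$. For deterministic $u$ and $q\ge2$,*
$$\Big\|\sum_xu_x\xi_x\Big\|_{L^q}\prec\ell\,\|u\|_2\|\xi_0\|_{L^q}.$$

*Proof.* Let $R=\lambda^{-\delta/2}\ell$. By the Gaussian Poincaré inequality, we may replace $\xi_x$ by its conditional expectation given $(B_z(t))_{|z-x|\le R}$, at negligible cost. The first claim follows.

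For the second, divide the torus into boxes with sides of order $R$. The sums over these boxes fall into boundedly many families of independent variables. The sum over a box has $L^q$ norm at most $CR\|\xi_0\|_{L^q}$ times the $\ell^2$ norm of $u$ on that box. Now apply the Marcinkiewicz–Zygmund inequality. ∎

## 4 Bounds on the current chains

Set
$$Y=GJ\bar G,\qquad Z=GJ\bar GJG,\qquad y_x=Y_{xx},\qquad\zeta_x=Z_{xx}.$$
We call $G,Y,Z$ and their conjugates *chains*, of degrees $0,1,2$. We call $g,y,\zeta$ and their conjugates *fields*, again of degrees $0,1,2$. The degree is denoted by $\deg$. We have $Y^T=-\bar Y$ and $Z^T=Z$, so $y$ is purely imaginary.

Itô's formula gives
$$\begin{aligned}dY={}&-(G\,dB\,Y+Y\,dB\,\bar G)+(GgY+Y\bar g\bar G+Gy\bar G)\,dt,\\dZ={}&-(G\,dB\,Z+Y\,dB\,\bar Y+Z\,dB\,G)\\&+(GgZ+Y\bar g\bar Y+ZgG+Gy\bar Y+Y\bar yG+G\zeta G)\,dt .\end{aligned}\tag{4.1}$$
So every chain satisfies
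$$dA=-\sum A_1\,dB\,A_2+\sum A_3\xi A_4\,dt,$$
with chains $A_i$ and fields $\xi$ whose degrees add up to $\deg A$ in each term. We call the pairs $(A_1,A_2)$ the *splittings* of $A$.

The identity $\bar G=G(1-2i\eta\bar G)$, whose last factor is unitary, gives
$$Y=-\partial G\,(1-2i\eta\bar G),\qquad Z=\tfrac12\partial^2G+\tfrac12G(\partial J)G+2i\eta(\partial G)\bar Y .$$
By Proposition 3.3, the entries of every chain are therefore negligible at distances beyond $\lambda^{-\delta}\ell$, and
$$\|A\|\prec\ell^{\deg A}/\eta,\qquad\|A\|_{(2)}\prec\ell^{\deg A}\eta^{-1/2}.\tag{4.2}$$

The diagonal of the first equation in (4.1) reads
$$dy=W\,dB+(\Theta y+\omega)\,dt,\qquad W=2i\operatorname{Im}(G\circ\bar Y),\qquad\omega=(K-\Theta)y-2i\operatorname{Im}\big((G\circ\bar Y)g\big).\tag{4.3}$$
Both $y$ and $\omega$ are local. They are centered because the reflection $x_1\mapsto-x_1$ changes the sign of $J$. In particular $y(0)=0$.

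**Proposition 4.1.** *If $\eta\le\lambda^3$, every chain $A$ and every field $\xi$ satisfy*
$$\|A\|_{(4)}^4\prec\lambda^2\ell^{4\deg A}/\eta,\qquad\|\xi\|_\infty\prec\lambda\ell^{\deg\xi}.$$

*Proof.* Degree zero is Proposition 3.2.

*Degree one.* We treat all $t\le T$. Suppose that the entries of $Y_t-Y_0$ are $\prec\varphi\ell_t$ for some constant $\varphi\ge\lambda$. This is true when $\varphi$ is a large power of $\lambda^{-1}$. Since $Y_0=J\operatorname{Im}M/\eta_0$, Lemma 3.1 and (4.2) give $\|Y\|_{(4)}^2\prec\varphi\ell^2\eta^{-1/2}$. So the quadratic variation of each entry of $Y$ grows at rate $\prec\lambda\varphi\ell^2/\eta$.

By (4.3),
$$y(t)=\int_0^tU_{s,t}\,(W_s\,dB_s+\omega_s\,ds).$$
The kernel $u$ of $U_{s,t}-1$ satisfies $\|u\|_2\prec\eta_s\lambda\eta_t^{-1/2}$ by (3.1). Also $\|W_s\|\prec\ell_s/\eta_s$. So in each coordinate, the quadratic variation of the stochastic integral grows at rate $\prec(\lambda\varphi\ell_s^2+\lambda^2\ell_t^2)/\eta_s$. The integral is therefore $\prec\sqrt{\lambda\varphi}\,\ell_t$.

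Interpolation gives $\|K-\Theta\|_{q\to q}\prec\lambda^{1/q}/\eta$. By stationarity,
$$\|\omega_0\|_{L^q}\prec\lambda^{1/q}\eta^{-1}\|y_0\|_{L^q}+\lambda\ell/\eta .$$
Since $\ell_s\|u\|_2\prec\ell_t/\ell_s$, Lemma 3.4 shows that $U_{s,t}$ increases this norm by a factor $\prec\ell_t/\ell_s$. Hence $\Gamma=\sup_t\|y_0(t)\|_{L^q}/\ell_t$ satisfies
$$\Gamma\prec\sqrt{\lambda\varphi}+\lambda^{1/q}\Gamma .$$
We absorb the last term. As $q$ is arbitrary, $\|y\|_\infty\prec\sqrt{\lambda\varphi}\,\ell$.

The entries of the drift of $Y$ are now $\prec\sqrt{\lambda\varphi}\,\ell/\eta$. So our hypothesis holds with $\sqrt{\lambda\varphi}$ in place of $\varphi$. Iterating gives $\varphi=\lambda$.

*Degree two.* Let $\Phi=\lambda\ell^2+\ell_0^2$, which increases with $t$. The entries of $Z_0$ are $\lesssim\int|\hat M|^3\lesssim\ell_0^2$. Suppose that the entries of $Z$ are $\prec\varphi\Phi$ with $\varphi\ge1$. Then $\|Z\|_{(4)}^2\prec\varphi\Phi\ell^2\eta^{-1/2}$, and each entry of the martingale in (4.1) is $\prec\sqrt\varphi\,\Phi$.

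All drift terms except $G\zeta G$ have entries $\prec\lambda\ell^2/\eta$. The diagonal of $G\zeta G$ is $\tilde K\zeta$. So Gronwall's lemma in $\ell^q$ and (3.5) give $\|\zeta\|_\infty\prec\sqrt\varphi\,\Phi$, and then the same bound holds for all entries of $Z$. Iterating gives $\varphi=1$. Finally, $\Phi\lesssim\lambda\ell^2$ when $\eta\le\lambda^3$. ∎

From now on we assume $\eta_T\le\lambda^3$ and $t\ge t_1$, where $\eta_{t_1}=\lambda^3$. We write
$$\theta=\eta/\lambda^3,\qquad\gamma=\lambda^{1/2}+\theta^{1/2},\qquad\varepsilon=(\lambda+\theta)^{1/8}.$$

**Lemma 4.2.** *For chains $A,A'$ of total degree $n$,*
$$d(A\circ A')=\sum(A_1\circ A_1')(A_2\circ A_2')\,dt+O_\prec(\lambda\ell^n\eta^{-2})\,dt+d\mathcal M,\qquad\|\mathcal M\|\prec\lambda^{1/2}\ell^n/\eta .\tag{4.4}$$
*The sum is over splittings, the error is in operator norm, and $\mathcal M$ is a martingale started at $t_1$. Moreover, the products*
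$$G\circ G,\quad G\circ Y,\quad G\circ\bar Y,\quad Y\circ Y,\quad G\circ Z\tag{4.5}$$
*and their conjugates have norm $\prec\gamma\ell^n/\eta$.*

*Proof.* The sum in (4.4) is the covariation term. The other drift terms contain a field, and they are bounded by (3.3), (4.2) and Proposition 4.1.

A typical coefficient of $dB_z$, applied to a vector $v$, is $x\mapsto(A_1)_{xz}(A'vA_2^T)_{xz}$. By (3.4), the squared norms of these vectors sum to $\prec\lambda\ell^{2n}\eta^{-3}\|v\|^2$. The adjoints have the same form. Lemma A.1 now bounds $\mathcal M$.

The claim for $G\circ G$ follows from Lemma 3.1 and Proposition 3.2. For $G\circ Y$, the sum in (4.4) is $\tilde K(G\circ Y)+(G\circ Y)K$. With high probability $\|\tilde K\|+\|K\|\le(\mu+\lambda^{1/3})/\eta$, so the Gronwall factor from time $s$ to time $t$ is at most $2\eta_s/\eta_t$. Starting from the bound (3.3) at $t_1$, we obtain
$$\|G\circ Y\|\prec(\ell_{t_1}+\lambda^{1/2}\ell_t)/\eta_t=\gamma\ell/\eta .$$
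The product $G\circ\bar Y=-(G\circ Y)^T$ has the same norm.

For $Y\circ Y$ and $G\circ Z$, each term of the sum either contains $\tilde K$ or its conjugate, or consists of two products of degree one. So the sum is $\prec\gamma\ell^2\eta^{-2}$, and integration proves the claim. ∎

We call the products in (4.5) and their conjugates *small*.

## 5 The drift of the conductivity

Let $F=Y\circ\bar Y$. We need two functions of the momentum:
$$\hat F(p)=\sum_xe^{ip\cdot x}\,\mathbb EF_{0x},\qquad\Sigma(p)=N^{-1}\mathbb E\Big|\sum_xe^{ip\cdot x}y_x\Big|^2 .$$

**Lemma 5.1.** *We have*
$$\int\hat\Theta^2\hat F\,dp=\frac{\mu^3}{6\pi\eta^3}+O_\prec(\varepsilon^2\eta^{-3}),\qquad\int\hat\Theta^2\Sigma\,dp\prec\varepsilon^2\eta^{-3}.$$

*Proof.* We claim that both $h=\hat F$ and $h=\Sigma$ satisfy
$$\dot h=2\hat\Theta h+O_\prec(\gamma\ell^2\eta^{-2}),\qquad|h|\prec\ell^2/\eta,\qquad h(p)=\alpha\eta^{-2}+O_\prec\big((\lambda^{1/2}+\ell^2|p|^2)\ell^2/\eta\big),\tag{5.1}$$
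with $\alpha=2\mu D$ for $\hat F$ and $\alpha=0$ for $\Sigma$.

For $F$, the sum in (4.4) is $KF+FK$ plus products of two small matrices. Together with (3.7), this gives the differential equation.

For $\Sigma$ we use (4.3). The quadratic variation contributes at most $\mathbb E\|W\|^2\prec\gamma^2\ell^2\eta^{-2}$. By (3.7) and Lemma 4.2,
$$\|\omega_0\|_{L^2}\prec\gamma\lambda\ell/\eta .\tag{5.2}$$
So Lemma 3.4 gives $\sum_x|\mathbb E\,\omega_x\bar y_0|\prec\gamma\ell^2\eta^{-2}$, and the equation follows.

In both cases $h$ is the Fourier transform of an even kernel of range $\prec\ell$ and total mass $\prec\ell^2/\eta$. It remains to find $h(0)$. We have $\hat F(0)=\mathbb E\langle Y^*Y\rangle=S/\eta^2$, to which (3.8) applies. Also $\Sigma(0)=0$, because $\sum_xy_x=\operatorname{tr}(J\bar GG)=0$. This proves (5.1).

Fix $t$, let $\theta=\theta_t$ and $A=\theta^{-1/8}$, and choose $s\in[t_1,t]$ with $\eta_s=\theta^{1/2}\lambda^3$. Solve (5.1) starting from $s$, using $\hat U_{s,t}\hat\Theta_s=\hat\Theta_t$ and $\hat\Theta_s=\mu\eta_s^{-1}(1+O(\ell_s^2|p|^2))$. This gives
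$$h_t(p)=\alpha\mu^{-2}\hat\Theta_t(p)^2+O_\prec\big((\gamma_s+\ell_s^2|p|^2)\,\ell_t^2/\eta_t\big).$$
For $|p|\le A/\ell_t$ we have $\gamma_s+\ell_s^2|p|^2\lesssim\varepsilon_t^2$. By (3.1), this error and the region $|p|>A/\ell_t$ both contribute $O_\prec(\varepsilon^2\eta^{-3})$ to $\int\hat\Theta^2h$. Finally, (3.2) gives
$$\int_{|p|\le A/\ell}\hat\Theta^4dp=(1+O(\varepsilon^2))\int_{\mathbb R^2}\frac{\mu^4}{(\eta+D|p|^2)^4}\frac{dp}{4\pi^2}=(1+O(\varepsilon^2))\frac{\mu^4}{12\pi D\eta^3}.$$
Multiplying by $\alpha\mu^{-2}$ proves both statements. ∎

For four chains of total degree two, write
$$[A^1A^2A^3A^4]=\mathbb E\sum_xA^1_{0x}A^2_{0x}A^3_{0x}A^4_{0x}.$$
By Proposition 4.1, this is $\prec\eta^{-2}$.

**Lemma 5.2.** *The quantities $[GGGZ]$, $[GGYY]$ and $[GG\bar Y\bar Y]$ are $\prec\varepsilon\eta^{-2}$, and*
$$[G\bar GY\bar Y]=\frac{\mu^2}{4\pi\eta^2}+O_\prec(\varepsilon\eta^{-2}).$$

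*Proof.* Apply Itô's formula. By (3.3), a drift term $A_3\xi A_4$ has rows of $\ell^4$ norm $\prec\lambda\eta^{-5/4}$, times the power of $\ell$ given by its degree. By Hölder's inequality, these terms contribute $O_\prec(\lambda^{1/2}\eta^{-3})$.

The covariation of the $i$-th and $j$-th factors contributes
$$\sum\mathbb E\big\langle(A_1^i\circ A_1^j)(A_2^i\circ A_2^j)(A^k\circ A^l)^T\big\rangle ,$$
where the sum is over splittings and $k,l$ are the two remaining indices. Each entrywise product $R$ of degree $n$ satisfies $\langle R^*R\rangle\prec\lambda^2\ell^{2n}/\eta$. So if one of the three products is small, the term is $\prec\gamma\lambda^2\ell^2\eta^{-2}=\gamma\eta^{-3}$.

For the first three quantities this always happens. The covariation of two factors $G$ produces $G\circ G$, and every other choice of $i,j$ leaves a small product $A^k\circ A^l$.

For the last quantity, three terms have no small factor. The pair $(G,\bar G)$ gives $\langle K^2F\rangle$, and the pair $(Y,\bar Y)$ gives $\langle(KF+FK)K\rangle$. By (3.7) and (3.1) we may replace $K^2$ by $\Theta^2$. Lemma 5.1 then yields
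$$\frac d{dt}[G\bar GY\bar Y]=3\int\hat\Theta^2\hat F\,dp+O_\prec(\gamma\eta^{-3})=\frac{\mu^3}{2\pi\eta^3}+O_\prec(\varepsilon\eta^{-3}).$$
Now integrate from $t_1$, using $\dot\eta=-\mu$. The initial values are $\prec\theta^2\eta^{-2}$, and $\int_{t_1}^t\varepsilon_s\eta_s^{-k}ds\lesssim\varepsilon_t\eta_t^{1-k}$ for $k\ge2$. ∎

**Proposition 5.3.** *For $t\ge t_1$,*
$$\frac d{dt}S(t,z_t)=-\frac{\mu}{4\pi\eta}+O_\prec(\varepsilon/\eta).$$

*Proof.* The first term of (2.1) has derivative $\frac12\operatorname{Re}\mathbb E\langle GgG\,\partial J\rangle\prec\lambda/\eta$. For the second term, Itô's formula gives
$$\frac d{dt}\mathbb E\langle GJ\bar GJ\rangle=\mathbb E|y_0|^2+2\operatorname{Re}\mathbb E\,g_0\zeta_0 .\tag{5.3}$$
The covariation term here is $\mathbb E\,(GJ\bar G)_{00}(\bar GJG)_{00}$. It is a square because the Hamiltonian is real.

Let $v=\mathbb E|y_0|^2=\int\Sigma\,dp$, so that $v\prec1/\eta$ by Proposition 4.1. By (4.3),
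$$\dot v=2[G\bar GY\bar Y]-2\operatorname{Re}[GG\bar Y\bar Y]+2\int\hat\Theta\Sigma\,dp+2\operatorname{Re}\mathbb E\,\bar y_0\omega_0 .$$
By Cauchy–Schwarz and Lemma 5.1, the integral is $\prec\varepsilon\eta^{-2}$. By (5.2), the last term is $\prec\gamma\eta^{-2}$. So Lemma 5.2 gives $\dot v=\mu^2/(2\pi\eta^2)+O_\prec(\varepsilon\eta^{-2})$. Integrating from $t_1$, we find
$$\mathbb E|y_0|^2=\frac{\mu}{2\pi\eta}+O_\prec(\varepsilon/\eta).$$

For the other term of (5.3), the diagonal of (4.1) reads
$$d\zeta=-(2G\circ Z-Y\circ Y)\,dB+\big(2(G\circ Z)g-(Y\circ Y)\bar g-2(G\circ Y)y+\tilde K\zeta\big)dt,$$
while $dg=-\tilde K\,dB+\tilde Kg\,dt$. In $\frac d{dt}\mathbb E\,g_0\zeta_0$, the covariation contributes $2[GGGZ]-[GGYY]\prec\varepsilon\eta^{-2}$.

By stationarity, every other term has the form $N^{-1}\mathbb E\,\xi^TR\,\xi'$, with two fields $\xi,\xi'$, a small matrix $R$, and total degree two. Such a term is $\prec\gamma\lambda^2\ell^2/\eta=\gamma\eta^{-2}$. At time $t_1$ we have $\mathbb E\,g_0\zeta_0\prec\lambda^{-3}=\theta_t/\eta_t$. Hence $\mathbb E\,g_0\zeta_0\prec\varepsilon/\eta$.

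Inserting the two estimates into (5.3), and multiplying by the factor $-\frac12$ in (2.1), proves the proposition. ∎

## Appendix A. A bound for matrix martingales

The following is a standard matrix concentration inequality; compare [T].

**Lemma A.1.** *Let $\mathcal M_t=\sum_z\int_0^tA_z\,dB_z$ with adapted $N\times N$ matrices $A_z$. Suppose that $\|\sum_zA_z^*A_z\|$ and $\|\sum_zA_zA_z^*\|$ are at most a deterministic $v(s)$ at time $s$. Then*
$$\mathbb P\Big(\sup_{s\le t}\|\mathcal M_s\|\ge u\Big)\le2N\exp\Big(-\frac{u^2}{2\int_0^tv}\Big).$$
*In particular $\|\mathcal M_t\|\prec(\int_0^tv)^{1/2}$ when $N$ is at most a power of $\lambda^{-1}$.*

*Proof.* Let $X$ be the Hermitian dilation of $\mathcal M$. The second derivative of $\operatorname{tr}e^{aX}$ in a Hermitian direction $A$ is at most $a^2\operatorname{tr}(e^{aX}A^2)$. So $\exp(-\frac{a^2}2\int_0^tv)\operatorname{tr}e^{aX_t}$ is a nonnegative supermartingale. Apply the maximal inequality and optimize over $a>0$. ∎
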